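\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintr}{Theorem}[section]
\newtheorem{propapp}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\wM}{\widetilde M}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Virtually contact hypersurfaces]
{Closed characteristics on virtually contact hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed virtually contact hypersurface in $\R^{2n}$ carries a closed characteristic. The same holds in every closed uniruled symplectic manifold, and for stably displaceable hypersurfaces in geometrically bounded, symplectically aspherical manifolds. This answers a question of Paternain for these hypersurfaces in all dimensions. Nothing is assumed about the fundamental group, the contact structure on the covering, or the derivatives of the contact form. The proof rests on a Hofer energy bound for holomorphic curves of any genus, which need not lift to the covering.
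\end{abstract}

\maketitle

\tableofcontents

\section{Introduction\label{sec:intro}}

The Weinstein conjecture \cite{wein79} asks for a closed characteristic on every closed hypersurface of contact type in a symplectic manifold. Viterbo \cite{vit87} settled the case of $\R^{2n}$, and Hofer--Zehnder \cite{hz94} replaced the contact condition by stability. Existence was later established in symplectic manifolds with enough holomorphic curves \cite{hv92,lt00,lu00}, for stably displaceable hypersurfaces \cite{sch06}, and on all closed contact $3$-manifolds \cite{tau07}. Without a condition of this kind a hypersurface may have no closed characteristic, even in $\R^{2n}$, see \cite{gin95,her99}.

Energy surfaces of magnetic systems often satisfy the contact condition only after passage to a covering. Throughout, a hypersurface $M$ in a symplectic manifold $(W,\Omega)$ is closed, connected and co-orientable. We write $\omega=\Omega|_{TM}$ and let $X$ be a vector field spanning $\ker\omega$. These data and a Riemannian metric are lifted to the universal covering $\wM$ without change of notation. Following Cieliebak--Frauenfelder--Paternain \cite{cfp10}, $M$ is called {\bf virtually contact} if, for a suitable sign of $X$, there is a $1$-form $\alpha$ on $\wM$ with
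\[
\rmd\alpha=\omega\,,\qquad
\sup|\alpha|<\infty\,,\qquad
\inf\alpha(X)>0\,.
\]
Allowing other coverings, as in \cite{wz18}, gives the same class. We call $M$ {\bf virtually stable} if the equation $\rmd\alpha=\omega$ is relaxed to
\[
i_X\rmd\alpha=0\,,\qquad\sup|\rmd\alpha|<\infty\,.
\]
Stable hypersurfaces and virtually contact hypersurfaces are both virtually stable.

Paternain asked whether virtually contact structures have periodic orbits, see \cite{bwz20}. Two general results are available. Cieliebak--Frauenfelder--Paternain \cite[Theorem 1.1]{cfp10} treat displaceable hypersurfaces for which $\pi_1M$ injects into $\pi_1W$. Bae--Wiegand--Zehmisch \cite{bwz20} assume that $\alpha$ is $C^3$-bounded and that $\ker\alpha$ contains a source of holomorphic discs, such as an overtwisted disc. Both methods look for orbits that close up on the covering. Neither gives the analogue of Viterbo's theorem: in $\R^{2n}$ the injectivity assumption makes $M$ simply connected, and hence of contact type.

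Recall that $M$ is {\bf stably displaceable} if a compactly supported Hamiltonian isotopy of $W\times T^*S^1$ displaces the product of $M$ with the zero section. Displaceable hypersurfaces have this property. As in \cite{bwz20}, a closed characteristic is called contractible if one of its iterates is.

\begin{thmintr}\label{thm:displ}
Let $(W,\Omega)$ be a geometrically bounded symplectic manifold such that $\Omega$ vanishes on $\pi_2W$. Then every stably displaceable, virtually stable hypersurface carries a closed characteristic that is contractible in $W$.

In particular, every virtually contact hypersurface in $\R^{2n}$ carries a closed characteristic.
\end{thmintr}

The proof is given in Section \ref{subsec:stab}. For each $n\geq3$ there are virtually contact hypersurfaces in $\R^{2n}$ that are not of contact type, see Example \ref{ex:euclid}.

Our second result extends the theorems of Liu--Tian \cite{lt00} and Lu \cite{lu00}. A closed symplectic manifold is {\bf uniruled} if it has a non-vanishing genus zero Gromov--Witten invariant in a non-zero class with a point insertion. Examples are $\C P^n$, all products with $S^2$, and all manifolds with a non-trivial Hamiltonian circle action \cite{mcd09}.

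\begin{thmintr}\label{thm:gw}
A virtually stable hypersurface $M$ in a closed symplectic manifold $(W,\Omega)$ carries a closed characteristic in each of the following cases:
\begin{enumerate}
\item $W$ is uniruled and $\omega$ vanishes on $\pi_2M$. The second condition is automatic if $M$ is virtually contact.
\item $M$ separates $W$, and there is a non-vanishing Gromov--Witten invariant, of any genus, with two insertions represented by cycles in different components of $W\setminus M$.
\end{enumerate}
\end{thmintr}

We prove this in Section \ref{subsec:gw}. To state the application to magnetic systems let $Q$ be a closed connected manifold of dimension at least $2$, and let $\sigma$ be a closed $2$-form on $Q$. The cotangent bundle $\tau\co T^*Q\to Q$ is equipped with the twisted form $\omega_\sigma=\rmd\mathbf p\wedge\rmd\mathbf q+\tau^*\sigma$.

\begin{thmintr}\label{thm:magn}
Assume that $\sigma$ vanishes on $\pi_2Q$, and let $M$ be a virtually stable hypersurface in $(T^*Q,\omega_\sigma)$.
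\begin{enumerate}
\item If $\tau(M)$ lies in the interior of a compact smooth domain $Q_1\neq Q$, then $M$ carries a closed characteristic whose projection is contractible in $Q_1$.
\item If $\sigma\neq0$ and $M$ lies in a certain neighbourhood of the zero section, which depends only on $\sigma$, then $M$ carries a closed characteristic whose projection is contractible in $Q$.
\end{enumerate}
\end{thmintr}

The proof is in Section \ref{subsec:magn}. The energy surfaces in \cite[Theorems 1.2 and 1.3]{bwz20} are shown there to be virtually contact, and they miss the fibre over the maximum of the potential. So both of those theorems are instances of part (1). In Appendix \ref{app:bounds} we also remove the $C^3$-bound from cases (1)--(4) of \cite[Theorem 1.1]{bwz20}. For abstract virtually contact manifolds Paternain's question contains the Weinstein conjecture, and we do not answer it in that generality.

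We obtain closed characteristics by stretching the neck along $M$ itself. The difficulty is that Stokes' theorem for $\alpha$ applies only to surfaces that lift to $\wM$, and a holomorphic pair of pants need not lift. On $M$ there may be no stabilising form, and for general hypersurfaces the slices of a curve in a long neck can become arbitrarily long. This is the feral behaviour discovered by Fish--Hofer \cite{fh23}.

We exclude it by combining two estimates. Over a part of the neck of bounded height, the length of the slices grows by at most a bounded factor, whatever the topology of the curve. Over a part of any height on which the curve has abelian fundamental group in $M$, the same is true, because $\alpha$ can be averaged over that group. For curves of bounded genus and area, the neck splits into boundedly many parts of these two kinds. The result is the Hofer energy bound of Proposition \ref{prop:bound}, which leads to the existence criterion of Theorem \ref{thm:crit}.

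The almost complex structures on the neck and the first estimate follow Fish--Hofer \cite{fh23,fh22}. The idea that bounded topology forces most of a long curve to be cylindrical is used by Cristofaro-Gardiner--Prasad \cite{cgp24} and Prasad \cite{pra24}. Averaging over amenable groups is familiar from the theory of Ma\~n\'e's critical values \cite{fm07}, and a related fact about tori is used in \cite{mer11}. The curves needed for Theorem \ref{thm:displ} come from a variant of the usual proof of the energy--capacity inequality, cf.\ \cite{fgs05}.

\section{A stretched geometry\label{sec:geom}}

In this section we average the form $\alpha$ and describe the almost complex structures on the neck. We then show that a complex line of small symplectic area is nearly tangent to a cylinder over a characteristic.

\subsection{A virtually stable structure}

Let $M$ be virtually stable. After scaling $\alpha$ there is a constant $K$ such that
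\begin{equation}\label{eq:vs}\tag{VS}
\alpha(X)\geq1\,,\qquad
i_X\rmd\alpha=0\,,\qquad
|\alpha|\leq K\,,\qquad
|\rmd\alpha|\leq K\,.
\end{equation}
These conditions are preserved by deck transformations and by convex combinations with constant coefficients. We fix a $1$-form $\lambda$ on $M$ with $\lambda(X)=1$ and set $\xi=\ker\lambda$. Nothing is assumed about $\rmd\lambda$.

\subsection{Abelian coverings}

\begin{lem}\label{lem:average}
Let $\Lambda\subset\pi_1M$ be a finitely generated abelian subgroup, let $Z\subset\wM/\Lambda$ be compact, and let $\eta>0$. Then there is a $1$-form $\hat\alpha$ on $\wM/\Lambda$ with
\[
\hat\alpha(X)\geq1\,,\qquad|\hat\alpha|\leq K\,,\qquad
\rmd\hat\alpha=\theta+\theta'\,,
\]
where $i_X\theta=0$, $|\theta|\leq K$, and $|\theta'|\leq\eta$ on $Z$.
\end{lem}

\begin{proof}
Choose generators $h_1,\ldots,h_r$ of $\Lambda$ and put
\[
\alpha_\nu=\frac1{\nu^r}\sum_{0\leq k_1,\ldots,k_r<\nu}
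\big(h_1^{k_1}\cdots h_r^{k_r}\big)^*\alpha\,.
\]
These forms satisfy \eqref{eq:vs}. Since the generators commute, $|h_i^*\alpha_\nu-\alpha_\nu|\leq2K/\nu$. Hence, for each fixed $h\in\Lambda$, the difference $h^*\alpha_\nu-\alpha_\nu$ tends to zero uniformly.

Let $\rho\geq0$ be a function on $\wM$ whose translates $\rho\circ h$, $h\in\Lambda$, form a locally finite partition of unity. The form
\[
\hat\alpha=\sum_{h\in\Lambda}h^*(\rho\,\alpha_\nu)
\]
is $\Lambda$-invariant. At each point it is a convex combination of translates of $\alpha$, which gives the first two inequalities. Because $\sum_h\rmd(\rho\circ h)=0$, its differential is the sum of the invariant forms
\[
\theta=\sum_h(\rho\circ h)\,h^*\rmd\alpha_\nu\,,\qquad
\theta'=\sum_h\rmd(\rho\circ h)\wedge(h^*\alpha_\nu-\alpha_\nu)\,.
\]
The form $\theta$ has the required properties by \eqref{eq:vs}. On a compact subset of $\wM$ that projects onto $Z$, only finitely many $h$ contribute to $\theta'$. So $|\theta'|\leq\eta$ there for large $\nu$.
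\end{proof}

\subsection{A long neck\label{subsec:neck}}

By the coisotropic neighbourhood theorem, for all small $\varepsilon\in(0,\frac12]$ the hypersurface has a closed neighbourhood $[-\varepsilon,\varepsilon]\times M$ on which
\[
\Omega=\omega+\rmd(s\lambda)=\rmd s\wedge\lambda+\omega_s\,,\qquad
\omega_s=\omega+s\,\rmd\lambda\,,
\]
and $\omega_s$ is non-degenerate on $\xi$. We call its interior $U$ a {\bf collar}. Let $X_s$ be the vector field on $M$ with $i_{X_s}\omega_s=0$ and $\lambda(X_s)=1$. Choose a smooth family of $\omega_s$-compatible complex structures $j_s$ on $\xi$.

For an integer $T\geq2$ identify $[-T,T]\times M$ with $\overline U$ by
\[
s=\phi(a)=\varepsilon\,\frac{\sinh a}{\sinh T}\,.
\]
All derivatives of $\phi$ are bounded by $1$, and
\begin{equation}\label{eq:phi}
\phi^2\leq\phi'\leq1\,,\qquad
\phi'\geq\varepsilon/\rme\quad\text{for }|a|\geq T-1\,.
\end{equation}
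In these coordinates $\Omega=\phi'\,\rmd a\wedge\lambda+\omega_\phi$. We define an $\Omega$-compatible almost complex structure $J_T$ on $\overline U$ by
\[
J_T\partial_a=X_\phi\,,\qquad J_T|_\xi=j_\phi\,.
\]
Lengths and areas in the neck are measured with the Hermitian metric
\[
m_T=\rmd a\otimes\rmd a+\lambda\otimes\lambda+\omega_\phi(\,.\,,j_\phi\,.\,)
\]
adapted to the splitting $\R\partial_a\oplus\R X_\phi\oplus\xi$. It is equivalent to the product metric, uniformly in $T$.

From now on $C$ denotes positive constants that depend only on $M$, $K$ and the choices made so far. In particular they do not depend on $T$ or on any curve.

\subsection{The tilt}

Let $v=p\,\partial_a+q\,X_\phi+w$, $w\in\xi$, be a unit vector. The number $|w|$ depends only on the complex line spanned by $v$. We define the {\bf tilt} $\delta>0$ of this line by
\[
\delta^2=|w|^2+\phi'\,.
\]
One has
\begin{equation}\label{eq:vertical}
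(\rmd a\wedge\lambda)(v,J_Tv)=1-|w|^2\geq1-\delta^2\,.
\end{equation}
Moreover $\Omega(v,J_Tv)=\phi'(1-|w|^2)+|w|^2$ is at least $\phi'$ and at least $|w|^2$. Therefore
\begin{equation}\label{eq:tilt}
\delta^2\leq2\,\Omega(v,J_Tv)\,.
\end{equation}

By \eqref{eq:phi} we have $|X_\phi-X|\leq C|\phi|\leq C\delta$. So the $M$-components of $v$ and $J_Tv$ differ from $qX$ and $pX$, respectively, by at most $C\delta$. For every $2$-covector $\theta$ on $M$ this gives
\begin{equation}\label{eq:forms}
|\theta(v,J_Tv)|\leq C|\theta|\,\delta\,,\qquad\text{and}\qquad
|\theta(v,J_Tv)|\leq C|\theta|\,\delta^2\quad\text{if }i_X\theta=0\,.
\end{equation}

\section{Holomorphic curves\label{sec:curves}}

Here we bound the lengths of the slices of a holomorphic curve in the neck in terms of its genus and its symplectic area.

\subsection{Slices}

Let $g\geq0$ and $E>0$. A {\bf curve of type $(g,E)$} in $U$ is a proper holomorphic map $u\co\Sigma\to U$ with $\int u^*\Omega\leq E$ that is not constant on any component. The Riemann surface $\Sigma$ has no boundary and may be disconnected. We require that the total genus of each compact subsurface be at most $g$.

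Let $u=(a,f)$ be such a curve for $J_T$, and let $\rmd A$ be its area form with respect to $m_T$. Away from the isolated critical points of $u$ the tilt is a function on $\Sigma$. By \eqref{eq:tilt},
\begin{equation}\label{eq:total}
\int_\Sigma\delta^2\,\rmd A\leq2E\,.
\end{equation}

For a regular value $t$ of $a$ the {\bf slice} $\Gamma_t=a^{-1}(t)$ is a finite union of circles. We orient it as the boundary of $\{a\leq t\}$. Since $\lambda\circ J_T=\rmd a$, its unit tangent vector is $v=qX_\phi+w$ with
\[
q=\sqrt{1-|w|^2}=|\nabla a|\,.
\]
In particular,
\begin{equation}\label{eq:tangent}
|v-X|\leq C\delta\,.
\end{equation}
We set
\[
L(t)=\operatorname{length}\Gamma_t\,,\qquad
\ell(t)=\int_{\Gamma_t}f^*\lambda\,,\qquad
D(t)=\int_{\Gamma_t}\delta^2\,,
\]
the last integral being taken with respect to arc length. From $1-\delta^2\leq q\leq1$ we get
\begin{equation}\label{eq:compare}
0\leq\ell(t)\leq L(t)\leq\ell(t)+D(t)\,.
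\end{equation}
For an interval $I$ the co-area formula and \eqref{eq:vertical} give
\begin{equation}\label{eq:coarea}
\int_ID\,\rmd t\leq\int_{a^{-1}(I)}\delta^2\,\rmd A\,,\qquad
\int_I\ell\,\rmd t\geq\int_{a^{-1}(I)}(1-\delta^2)\,\rmd A\,.
\end{equation}

Put $N=2T-1$. By \eqref{eq:total} and \eqref{eq:coarea} we can choose regular values
\[
t_i\in(-T+i,-T+i+1)\,,\qquad i=0,\ldots,N\,,
\]
with $D(t_i)\leq2E$. On the first and the last of these slices, $\delta^2\geq\varepsilon/\rme$ by \eqref{eq:phi}. Hence
\begin{equation}\label{eq:ends}
L(t_0)+L(t_N)\leq CE\,.
\end{equation}
The intervals $[t_{i-1},t_i]$ are called {\bf slabs}. For $i<k$ we write $S_{ik}=a^{-1}([t_i,t_k])$.

\subsection{Growth over bounded height}

\begin{lem}\label{lem:short}
If $t<t'\leq t+2$ are regular values of $a$, then $\ell(t')\leq C\big(\ell(t)+E\big)$.
\end{lem}

\begin{proof}
By \eqref{eq:vertical} and \eqref{eq:forms}, on $a^{-1}([t,t'])$ we have
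\[
u^*\rmd(\rme^{t-a}\lambda)
=\rme^{t-a}\,u^*(\rmd\lambda-\rmd a\wedge\lambda)
\leq\rme^{t-a}(C\delta-1+\delta^2)\,\rmd A\,.
\]
Since $C\delta\leq1+C^2\delta^2/4$, the right-hand side is at most a constant times $\delta^2\,\rmd A$. Stokes' theorem and \eqref{eq:total} yield $\rme^{t-t'}\ell(t')-\ell(t)\leq CE$.
\end{proof}

\subsection{Growth along abelian parts}

We call $S_{ik}$ {\bf abelian} if $f$ maps the fundamental group of each of its components to an abelian subgroup of $\pi_1M$. The next estimate does not depend on the height $t_k-t_i$.

\begin{lem}\label{lem:long}
If $S_{ik}$ is abelian, then $\ell(t_k)\leq C\big(\ell(t_i)+E\big)$.
\end{lem}

\begin{proof}
On each component of $S_{ik}$ the map $f$ lifts to a covering $\wM/\Lambda$ with $\Lambda$ finitely generated and abelian. Apply Lemma \ref{lem:average} to the image of the lift, with $\eta=\min\sqrt{\phi'}$, so that $\eta\leq\delta$ everywhere. Pulling back the resulting forms we obtain a $1$-form $\beta$ on $S_{ik}$.

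By \eqref{eq:forms} we have $|\rmd\beta|\leq C\delta^2\,\rmd A$. So Stokes' theorem and \eqref{eq:total} give
\[
\int_{\Gamma_{t_k}}\beta\leq\int_{\Gamma_{t_i}}\beta+CE\,.
\]
On the unit tangent vector $v$ of either slice we have $\beta(v)\leq C$. By \eqref{eq:tangent} we also have $\beta(v)\geq1-C\delta\geq\frac12-\frac12C^2\delta^2$. Thus
\[
\tfrac12L(t_k)\leq C\big(L(t_i)+D(t_k)+E\big)\,.
\]
The claim follows from \eqref{eq:compare}, because $D(t_i),D(t_k)\leq2E$.
\end{proof}

\subsection{Exceptional slabs}

\begin{lem}\label{lem:topology}
One can mark at most $2g+CE$ slabs so that $S_{ik}$ is abelian whenever $[t_i,t_k]$ contains no marked slab.
\end{lem}

\begin{proof}
There is a $\varrho>0$, independent of $T$, such that every loop of length less than $\varrho$ is contractible in $M$. Attach a disc to each boundary circle of $S_{0N}$ of length less than $\varrho$, and extend $f$ continuously over these discs. We obtain a compact oriented surface $\hat S$ of total genus at most $g$. By \eqref{eq:ends} it has $b\leq CE$ boundary circles.

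Components of $\hat S$ with $\chi\geq0$ have abelian fundamental group. We discard them. What remains has $-\chi(\hat S)\leq2g+b$.

Consider the circles of the slices $\Gamma_{t_0},\ldots,\Gamma_{t_N}$ that lie in the interior of $\hat S$. Call such a circle trivial if it bounds a disc in $\hat S$. As no component is a sphere, this disc is unique, and any two of these discs are nested or disjoint. They contain no non-trivial circle.

Cut $\hat S$ along the non-trivial circles. None of the resulting pieces is a disc, a sphere or a torus. So each piece $P$ is an annulus or has $\chi(P)<0$, and the second case occurs at most $2g+b$ times.

Remove from $P$ the interiors of the maximal discs bounded by trivial circles, and call the result $P^\circ$. This is a connected subsurface of $S_{0N}$ whose interior meets none of the slices $\Gamma_{t_j}$. Hence $a(P^\circ)$ lies in a single slab. We mark that slab if $\chi(P)<0$.

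Suppose that $[t_i,t_k]$ contains no marked slab. Let $A$ be the union of the pieces $P$ with $P^\circ\subset S_{ik}$. These pieces are annuli glued along boundary circles, and $\hat S$ has no torus component. So all components of $A$ are annuli.

Let $Z$ be a component of $S_{ik}$ in $\hat S$ that is not contained in $A$. Then $Z$ has a point outside $A$ that lies on none of the slices $\Gamma_{t_j}$. This point belongs to a piece $P$ with $P^\circ\not\subset S_{ik}$. The interior of $P^\circ$ is disjoint from $S_{ik}$, so the point lies in one of the maximal discs of $P$. That disc is surrounded by the interior of $P^\circ$, and therefore it contains $Z$.

Thus every component of $S_{ik}$ in $\hat S$ lies in an annulus or a disc, over which $f$ is defined. The lemma follows.
\end{proof}

\subsection{A Hofer energy bound}

\begin{prop}\label{prop:bound}
For all $g$ and $E$ there is a constant $B>0$, independent of $T$, with the following property. Every $J_T$-holomorphic curve of type $(g,E)$ satisfies $\ell(t)\leq B$ at all regular values $t\in[-T+1,T-1]$.
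\end{prop}

\begin{proof}
Let $\mu\leq2g+CE$ be the number of marked slabs. One gets from $t_0$ to any $t_k$ in at most $2\mu+1$ steps, each of which crosses either one marked slab or a run of unmarked slabs. By Lemmas \ref{lem:short}, \ref{lem:long} and \ref{lem:topology}, each step multiplies $\ell+E$ by at most a constant $C$. One more application of Lemma \ref{lem:short} reaches $t$. Since $\ell(t_0)\leq CE$ by \eqref{eq:ends}, we may take
\[
B=E\,\rme^{C(1+g+E)}\,.\qedhere
\]
\end{proof}

\section{Compactness\label{sec:comp}}

The bound just proved allows us to pass from slices to closed characteristics by the Arzel\`a--Ascoli theorem. No compactness theorem for the curves themselves is needed.

\subsection{Monotonicity\label{subsec:mono}}

We use the monotonicity lemma in the following form, see \cite[Chapter II]{hum97} and \cite{sik94}. A non-constant holomorphic curve that passes through the centre of a small ball, and is proper in that ball, has area at least a constant times the square of the radius. The constants depend only on local bounds for the almost complex structure and the metric.

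The structures $(J_T,m_T)$ have uniformly bounded derivatives in the coordinates of the neck. Hence there is an $\hbar>0$, independent of $T$, such that
\begin{equation}\label{eq:mono}
\int_{a^{-1}(I)}\rmd A\geq\hbar
\end{equation}
for every interval $I\subset(-T,T)$ of length one whose midpoint is a value of $a$.

\subsection{An existence criterion}

A curve in $U$ is said to {\bf cross half of the collar} if it meets all levels $s\in[0,\varepsilon)$ or all levels $s\in(-\varepsilon,0]$. By properness this holds for every connected non-compact curve that meets $M$.

\begin{thm}\label{thm:crit}
Let $U$ be a collar of a virtually stable hypersurface $M\subset W$. Suppose that there are $g$ and $E$ such that every compatible almost complex structure on $\overline U$ admits a curve of type $(g,E)$ crossing half of the collar. Then $M$ carries a closed characteristic.

If these curves map all loops to contractible loops in $W$, then the closed characteristic can be chosen contractible in $W$.
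\end{thm}

\begin{proof}
Fix $\vartheta\in(0,1)$ and take such a curve for $J_T$. There are $T-1$ unit intervals in $[-T+1,T-1]$, with disjoint interiors, whose midpoints are values of $a$. By \eqref{eq:total} one of them, say $I$, satisfies
\[
\kappa:=\int_{a^{-1}(I)}\delta^2\,\rmd A\leq\frac{2E}{T-1}\,.
\]
By \eqref{eq:coarea} and \eqref{eq:mono} we have $\int_ID\leq\kappa$ and $\int_I\ell\geq\hbar-\kappa$. So for large $T$ there is a regular value $t\in I$ with $D(t)<\vartheta\,\ell(t)$.

Proposition \ref{prop:bound} and \eqref{eq:compare} give $L(t)\leq2B$ and $D(t)<\vartheta L(t)$. Hence some circle of $\Gamma_t$ has length at most $2B$, and the mean value of $\delta^2$ on it is less than $\vartheta$.

Parametrise this circle by arc length, and iterate it until its period $P$ lies in $[2B,4B]$. Composition with $f$ yields a $P$-periodic curve $x\co\R\to M$ with $|\dot x|\leq C$. By \eqref{eq:tangent} and the Cauchy--Schwarz inequality,
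\[
\int_0^P\big|\dot x-X(x)\big|\leq C\sqrt\vartheta\,P\,.
\]

Let $\vartheta$ tend to zero. Along a subsequence the periods converge in $[2B,4B]$, and the curves converge locally uniformly. The limit is periodic and satisfies the integral form of $\dot x=X(x)$. As $X$ has no zeros, it parametrises a closed characteristic. The last assertion holds because a uniform limit of contractible loops is contractible.
\end{proof}

\section{Closed characteristics\label{sec:appl}}

It remains to supply the curves required in Theorem \ref{thm:crit}. Doing so proves the theorems of the introduction.

\subsection{Curves in displaceable sets}

Call a compatible almost complex structure $J$ on $(W,\Omega)$ {\bf bounded} if $\Omega(\,.\,,J\,.\,)$ is uniformly equivalent to a complete metric with sectional curvature bounded above and injectivity radius bounded away from zero. The manifold is {\bf geometrically bounded} if such a $J$ exists. Boundedness is preserved by changes on a compact set and by products with the flat cylinder $T^*S^1$.

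Assume that $J$ is bounded and that $\Omega$ vanishes on $\pi_2W$. Let $S^1=\R/\Z$ and $i_{X_H}\Omega=-\rmd H$. For a compactly supported function $H$ on $\R\times S^1\times W$ consider the equation
\begin{equation}\label{eq:floer}
\partial_su+J\big(\partial_tu-X_{H_{s,t}}(u)\big)=0\,,\qquad
u\co\R\times S^1\to W\,.
\end{equation}
We use three standard facts, see \cite[Chapters 4, 8, 9]{ms04} and, for the $C^0$-bounds, \cite{sik94}.
\begin{enumerate}
\item[(F1)] Solutions of finite energy extend smoothly over $s=\pm\infty$ and satisfy
\[
\mathcal E(u):=\int|\partial_su|^2\,\rmd s\,\rmd t
=\int(\partial_sH)_{s,t}(u)\,\rmd s\,\rmd t\,.
\]
\item[(F2)] Suppose the Hamiltonians are supported over a fixed compact subset of $W$ and are uniformly bounded with all derivatives. Then solutions of bounded energy through a fixed point stay in a compact set and have bounded derivatives of all orders.
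\item[(F3)] For each $p\in W$ there is a solution of finite energy with $u(+\infty)=p$.
\end{enumerate}
Fact (F2) follows from monotonicity and the absence of holomorphic spheres. Fact (F3) follows by deforming $H$ to zero, where the constant map is the only solution and is regular.

We write $\|G\|=\int_0^1(\max G_t-\min G_t)\,\rmd t$ for the Hofer norm of a compactly supported Hamiltonian $G$.

\begin{lem}\label{lem:displ}
Let $O\subset W$ be a relatively compact open set whose closure is displaced by the time-one map of $G$. Then for every bounded $J$ and every $p\in O$ there is a proper $J$-holomorphic map $u\co\Sigma\to O$ through $p$ with $\int u^*\Omega\leq2\|G\|$. The domain $\Sigma$ is a connected non-compact open subset of $S^2$, and $u$ maps all loops to contractible loops in $W$.
\end{lem}

\begin{proof}
After a reparametrisation, $G_t$ vanishes unless $t\in(0,\frac12)$. Let $\chi\geq0$ be a function with support in $(\frac12,1)$ and integral $1$. Fix $m>\|G\|$. Choose $F\co W\to[0,m]$ with $F=m$ on $O$, such that $\supp F$ is compact and still displaced.

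\smallskip
{\bf Step 1.} There is a $c>0$ such that
\begin{equation}\label{eq:gap}
\int_0^1\big|\dot x-X_{G_t+b\chi(t)F}(x)\big|^2\,\rmd t\geq c
\end{equation}
for all $b\in[0,1]$ and all loops $x$ with $x(t)\in\supp F$ for some $t\in[\frac12,1]$.

Otherwise the Arzel\`a--Ascoli theorem produces a $1$-periodic orbit $x$ of some $G_t+b\chi(t)F$ with this last property. The flow of $F$ preserves $\supp F$, so both $x(\frac12)$ and $x(1)=x(0)$ lie in $\supp F$. But $x(\frac12)$ is the image of $x(0)$ under the displacing map. This is a contradiction.

\smallskip
{\bf Step 2.} For $R>0$ consider
\[
H_{s,t}=b_1(s)\,G_t+b_2(s)\,\chi(t)F\,.
\]
The functions $b_1,b_2$ start at $0$. As $s$ increases they change monotonically, in the following consecutive stages:
\begin{enumerate}
\item[(i)] $b_1$ rises to $1$;
\item[(ii)] $b_2$ rises to $1$, so slowly that $b_2'\leq c/2m$;
\item[(iii)] $b_1$ falls to $0$, which it reaches at $s=-R$;
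\item[(iv)] both are constant on $[-R,0]$;
\item[(v)] $b_2$ falls to $0$ on $[0,1]$.
\end{enumerate}
Only the length of stage (iv) depends on $R$. Let $u_R$ be a solution given by (F3).

We estimate the right-hand side of (F1). Stages (i) and (iii) together contribute at most $\|G\|$. In stage (ii) the $t$-integral at a given $s$ is at most $c/2$. It vanishes unless \eqref{eq:gap} applies to $u_R(s,\,.\,)$, and then $\int|\partial_su_R|^2\,\rmd t\geq c$. So this stage contributes at most $\frac12\mathcal E(u_R)$. Stage (v) contributes $-\Phi(u_R)$, where
\[
\Phi(u)=\int_0^1\!\!\int_0^1|b_2'(s)|\,\chi(t)\,F(u)\,\rmd s\,\rmd t\geq0\,.
\]
Altogether,
\[
\tfrac12\,\mathcal E(u_R)+\Phi(u_R)\leq\|G\|\,.
\]

\smallskip
{\bf Step 3.} Use the coordinate $z=\rme^{-2\pi(s+\rmi t)}$ and let $R\to\infty$. By (F2) a subsequence converges in $C^\infty_{\mathrm{loc}}(\C)$. The limit $u$ solves \eqref{eq:floer} for the Hamiltonian $b_2(s)\chi(t)F$, where now $b_2=1$ for $s\leq0$. It satisfies
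\[
u(0)=p\,,\qquad\mathcal E(u)\leq2\|G\|\,,\qquad\Phi(u)\leq\|G\|<m\,.
\]
By the last inequality the image of $u$ is not contained in $O$. As $F$ is constant on $O$, the map $u$ is holomorphic on $u^{-1}(O)$, and its area there is at most $2\|G\|$.

If $u(z)$ leaves every compact subset of $O$ as $z\to\infty$, then $u^{-1}(O)\to O$ is proper. Otherwise $u(z_\nu)\to x\in O$ for a sequence $z_\nu\to\infty$. Since the energy is finite, a subsequence of the circles $u(\{|z|=|z_\nu|\})$ converges to a periodic orbit of $\chi F$ through $x$. This orbit is constant. The energy of $u$ on $\{|z|\geq|z_\nu|\}$ tends to zero, so by monotonicity $u$ cannot leave a given small ball about $x$ between two of these circles, once $\nu$ is large. Hence $u(z)\to x$ as $z\to\infty$, and the singularity at $\infty$ is removable. After this extension $u^{-1}(O)\to O$ is again proper.

In both cases let $\Sigma$ be the component of $u^{-1}(O)$ that contains $0$. It is not all of $S^2$, because $u$ leaves $O$. So it is non-compact. Loops in $\Sigma$ are contractible in the domain of $u$, which is $\C$ or $S^2$.
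\end{proof}

\subsection{Stable displacement\label{subsec:stab}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:displ}}]
Write $(\theta,y)$ for the coordinates on $T^*S^1$. Choose a collar $U$ of $M$, a relatively compact open set $U'\supset\overline U$, and $r>0$, such that a Hamiltonian $G$ displaces $\overline{U'}\times\{|y|\leq r\}$.

The $k$-fold covering $(\theta,y)\mapsto(k\theta,y/k)$ is symplectic. The pull back of $G$ has compact support and the same Hofer norm, and it displaces the closure of
\[
O_k=U'\times\{|y|<kr\}\,.
\]
Put $E=2\|G\|$.

Given a compatible almost complex structure on $\overline U$, extend it to a bounded $J$ on $W$. Fix $p\in M$. Apply Lemma \ref{lem:displ} to $O_k$, the product structure $J\oplus\rmi$ and the point $(p,0,0)$. We obtain a proper curve $u=(u_1,u_2)\co\Sigma\to O_k$ of area at most $E$. Let $\Sigma'$ be the component of $u_1^{-1}(U)$ containing a preimage of $(p,0,0)$.

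By monotonicity there are $r_0\in(0,\frac12)$ and $\hbar_0>0$, which depend on $J$ but not on $k$, with the following property. If $z\in\Sigma'$ has $|y|\leq kr-1$, then $u$ has area at least $\hbar_0$ in the $r_0$-ball about $u(z)$.

Choose an integer $l>E/\hbar_0$, and then $k$ with $kr\geq l+1$. If $|y|$ attained the value $l$ on the connected set $\Sigma'$, it would attain all of $0,1,\ldots,l$. The corresponding balls are disjoint, so the area would exceed $E$. Hence $|y|<l$ on $\Sigma'$, and $u_1\co\Sigma'\to U$ is proper.

The surface $\Sigma'$ is non-compact, being open in the connected non-compact surface $\Sigma$. So $u_1|_{\Sigma'}$ is a curve of type $(0,E)$ that crosses half of the collar. It maps all loops to contractible loops in $W$. Now Theorem \ref{thm:crit} applies.

The statement about $\R^{2n}$ follows because all compact subsets are displaceable there.
\end{proof}

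\subsection{Gromov--Witten invariants\label{subsec:gw}}

We need only one property of Gromov--Witten invariants. If an invariant of genus $g$ in the class $A$ is non-zero, then for every compatible $J$ there is a connected stable $J$-holomorphic curve of arithmetic genus $g$ in the class $A$ that meets given cycles representing the insertions.

\begin{proof}[{\bf Proof of Theorem \ref{thm:gw}}]
Put $E=\Omega(A)$. Every compatible almost complex structure on a closed collar extends to one on $W$.

In case (1), place the point constraint on $M$. The stable curve has a component that is a non-constant sphere through this point, of area at most $E$. This sphere is not contained in $U$, because its area is positive and $\Omega$ vanishes on $\pi_2U=\pi_2M$. Its restriction to the preimage of $U$ is a curve of type $(0,E)$ crossing half of the collar. If $M$ is virtually contact, then $\omega$ vanishes on $\pi_2M$, since spheres lift to $\wM$.

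In case (2), choose $U$ disjoint from the two cycles. The stable curve is connected, so it meets every level of the collar. Normalise it, omit the constant components, and restrict to the preimage of $U$. The result is a curve of type $(g,E)$ that meets every level.

In both cases we conclude with Theorem \ref{thm:crit}.
\end{proof}

\begin{rem}
The condition on $\pi_2M$ in case (1) cannot be dropped. An irrational linear symplectic form on $T^4$ admits a stable hypersurface $T^3$ without closed characteristics, see \cite{hz94}. Its product with $S^2$ is a stable hypersurface without closed characteristics in a uniruled manifold.
\end{rem}

\subsection{Magnetic energy surfaces\label{subsec:magn}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:magn}}]
Twisted cotangent bundles of closed manifolds are geometrically bounded, see \cite[Section 1]{cfp10}. The form $\omega_\sigma$ vanishes on spheres if $\sigma$ does.

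For (1) we may assume that $Q_1$ is connected. Let $Q_2$ be the double of $Q_1$. Choose a smooth map $\pi\co Q_2\to Q_1$ that is the identity near $\tau(M)$ in the first copy of $Q_1$. Then $\pi^*\sigma$ is closed and vanishes on $\pi_2Q_2$, and we can regard $M$ as a hypersurface in $(T^*Q_2,\omega_{\pi^*\sigma})$.

Take a Morse function $h$ on $Q_2$ with all critical points in the second copy. The Hamiltonian flow of $-h\circ\tau$ translates the fibres by $t\,\rmd h$. For large $t$ it displaces the compact set $M$, and it can be cut off to have compact support. Theorem \ref{thm:displ} yields a closed characteristic whose projection is contractible in $Q_2$. Applying $\pi$ shows that the projection is contractible in $Q_1$.

For (2), the zero section is not Lagrangian. By the theorem of Laudenbach--Sikorav \cite{ls94} and Polterovich \cite{pol95} it is stably displaceable, see \cite{sch06}. Then so is a neighbourhood of it, and Theorem \ref{thm:displ} applies.
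\end{proof}

\begin{ex}\label{ex:euclid}
Paternain--Paternain \cite{pp97} constructed an exact magnetic system on a surface $S$ of genus two whose Ma\~n\'e critical value $c$ is smaller than the strict critical value $c_0$. Neither value changes under a product with a flat torus, because primitives can be pulled back from $S$ and restricted to $S$. On $Q=S\times T^{n-2}$, $n\geq3$, the levels of energy in $(c,c_0]$ are therefore virtually contact but not of contact type, see \cite[Section 1]{cfp10}.

The manifold $Q$ has a Lagrangian embedding into $\R^{2n}$, see \cite{alp94}. Translation by a primitive of the magnetic form, followed by a dilation of the fibres, moves such a level into a Weinstein neighbourhood of $Q$. This changes $\omega$ only by a constant factor. We obtain virtually contact hypersurfaces in $\R^{2n}$ that are not of contact type.
\end{ex}

\appendix
\section{Higher order bounds on primitives\label{app:bounds}}

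The proofs above use no bounds on the covariant derivatives of $\alpha$. In the virtually contact case such bounds can in fact always be arranged.

\begin{propapp}\label{prop:smooth}
Let $M'\to M$ be a covering, and let $\alpha$ be a bounded primitive of $\omega$ on $M'$ with $\alpha(X)\geq c>0$. Then there is a primitive $\alpha'$ with $\alpha'(X)\geq c/2$ that is bounded together with all its covariant derivatives. It is the pull back of $\alpha$ under a diffeomorphism of $M'$.
\end{propapp}

\begin{proof}
Cover $M$ by finitely many flow boxes in which $X$ is a coordinate vector field. Choose a subordinate partition of unity, and primitives of $\omega$ on the closures of the boxes. Lifting to $M'$ gives boxes $B_\nu$, functions $\rho_\nu$ and primitives $\beta_\nu$. On $B_\nu$ we have $\alpha=\beta_\nu+\rmd f_\nu$, where the functions $f_\nu$ are uniformly Lipschitz.

Let $f_\nu^r$ be the mollification of $f_\nu$ at a small scale $r$ in the coordinates of the box. Near $\supp\rho_\nu$, and uniformly in $\nu$, we have
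\[
|f_\nu^r-f_\nu|\leq Cr\,,\qquad
(\beta_\nu+\rmd f_\nu^r)(X)\geq c-Cr\,.
\]
For fixed $r$, the forms $\rmd f_\nu^r$ are uniformly bounded with all derivatives. Put $\varphi=\sum\rho_\nu(f_\nu^r-f_\nu)$ and
\[
\alpha'=\alpha+\rmd\varphi
=\sum\rho_\nu\,(\beta_\nu+\rmd f_\nu^r)+\sum(f_\nu^r-f_\nu)\,\rmd\rho_\nu\,.
\]
The second sum is of order $r$, so $\alpha'(X)\geq c/2$ for small $r$.

The first sum is bounded with all derivatives. To estimate the derivatives of the second sum at a point $x\in B_\mu$, normalise $f_\mu(x)=0$ and add $f_\mu\sum\rmd\rho_\nu=0$. The new coefficients $f_\nu^r-f_\nu+f_\mu$ are bounded at $x$. Their differentials $\rmd f_\nu^r+\beta_\nu-\beta_\mu$ are bounded with all derivatives. This proves the bounds on $\alpha'$.

Finally, let $\alpha_t=\alpha+t\,\rmd\varphi$ for $t\in[0,1]$. The vector field $Y_t=-\varphi X/\alpha_t(X)$ is bounded, so its flow $\psi_t$ exists. Since $L_{Y_t}\alpha_t=-\rmd\varphi$, we have $\psi_t^*\alpha_t=\alpha$.
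\end{proof}

Conditions (1)--(4) of \cite[Theorem 1.1]{bwz20} depend only on the contactomorphism type of $(M',\ker\alpha)$. The forms $\alpha$ and $\alpha'$ have the same Reeb orbits up to parametrisation. So by Proposition \ref{prop:smooth} that theorem holds in these cases without the $C^3$-bound. If $M$ is not orientable, one first replaces it by its orientation covering, through which $M'\to M$ factors.

\end{document}
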